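# Anosov diffeomorphisms and manifolds that fibre over a hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gogolev and Lafont asked whether a product of two closed aspherical surfaces, at least one of them hyperbolic, can carry an Anosov diffeomorphism. We show that it cannot. More generally, the product of a closed negatively curved manifold with any closed manifold carries no Anosov diffeomorphism, transitive or not. We also show that no closed manifold fibring over a hyperbolic surface carries a transitive one. This completes the proof of the Anosov–Smale conjecture for geometric 4-manifolds and for nonpositively curved locally symmetric spaces.

## 1. Introduction

All manifolds are smooth and connected. The Anosov–Smale conjecture predicts that every Anosov diffeomorphism of a closed manifold is topologically conjugate to an affine map of an infranilmanifold. It is not even known that Anosov diffeomorphisms are transitive.

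### Previous results

The conjecture holds in codimension one [Fr, Ne] and on infranilmanifolds [Fr, Ma]. The closest known obstructions are the following.

- Closed negatively curved manifolds carry no Anosov diffeomorphism (Yano [Ya], Gogolev–Lafont [GL]).
- Gogolev and Lafont excluded $B\times N$ when $N$ is an infranilmanifold and $B$ is aspherical with $\mathrm{Out}(\pi_1B)$ finite, under two further conditions on $\pi_1B$. Neofytidis [N2] weakened those conditions. Hyperbolic surfaces are not covered, since their mapping class groups are infinite.
- Transitive Anosov diffeomorphisms are excluded on various sphere bundles [GR], and on products of a negatively curved manifold with a rational homology sphere [N1].
- Neofytidis [N3] excluded closed 4-manifolds with a Thurston geometry other than $\mathbb R^4$, $\mathbb H^2\times\mathbb R^2$ and reducible $\mathbb H^2\times\mathbb H^2$. He assumed transitivity only for the geometries $S^2\times\mathbb R^2$ and $S^2\times\mathbb H^2$.

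The missing geometries lead to the following question [GL, §7.2], [N3, Problem 1.2].

> Does a product of two closed aspherical surfaces, at least one of which is hyperbolic, admit an Anosov diffeomorphism?

The best partial answer I know is due to D. Zhang [Zh]. It excludes Anosov diffeomorphisms that are at once transitive, have global product structure, and are homotopic to a product of two pseudo-Anosov maps.

### New results

**Theorem A.** *Let $p:M\to\Sigma$ be a smooth fibre bundle with closed fibre $N$ over a closed surface with $\chi(\Sigma)<0$.*

1. *$M$ carries no transitive Anosov diffeomorphism.*
2. *If the monodromy diffeomorphisms of $N$ lie in finitely many homotopy classes, then $M$ carries no Anosov diffeomorphism. In particular, $\Sigma\times N$ carries none.*

**Theorem B.** *Let $N$ be any closed manifold. Let $B$ be a closed manifold of dimension at least two that is*

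- *negatively curved, or*
- *locally symmetric of noncompact type, or*
- *an aspherical 3-manifold not finitely covered by a torus bundle over the circle.*

*Then $B\times N$ carries no Anosov diffeomorphism.*

**Corollary C.** *Let $M$ be a closed 4-manifold with a Thurston geometry, or a closed nonpositively curved locally symmetric space. If $M$ carries an Anosov diffeomorphism $f$, then $M$ is flat and $f$ is topologically conjugate to an affine map.*

We do not settle the nontransitive case for bundles with infinite monodromy.

### Method

The idea of cutting along an invariant decomposition comes from the classification of Anosov tori by Rodriguez Hertz, Rodriguez Hertz and Ures [RRU]. They cut along the JSJ decomposition, which the diffeomorphism must preserve, and test the hyperbolic dynamics against each piece. Duality shows that an Anosov torus cannot be the only boundary component of a piece. The intersections of a surface with its high iterates then produce a configuration that the piece cannot contain.

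We cut along the Nielsen–Thurston decomposition of the map induced on $\Sigma$, which corresponds to the JSJ decomposition of its mapping torus. Their duality step has an analogue in a conservation law, (6.1): unstable leaves that carry flux out of a piece must use at least two exits. Likewise, stable leaves must use two entrances. Counting intersections of high iterates of discs (Proposition 4.1) shows that each of these entrances is adjacent to each of these exits. A piece with three or more prongs has no such configuration.

We also use averaging over leaves in the manner of Plante [Pl] and Ruelle–Sullivan [RS], Conley's attractor filtrations [Co], and Handel's shadowing of periodic orbits [Ha].

## 2. Hyperbolic preliminaries

Let $f$ be an Anosov diffeomorphism of a closed manifold $M$. Put $d=\dim M$ and $u=\dim E^u$. Cohomology has real coefficients.

By structural stability we may take $f$ to be $C^\infty$. Some power of $f$ lifts to any given finite cover, and transitivity passes to powers and to such lifts. So we assume that $E^u$ and $E^s$ are oriented and that $f$ preserves both orientations. We freely replace $f$ by a power.

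Let $F$ be a diffeomorphism of a cover $X$ of $M$ that lifts a positive power of $f$. Give $X$ the lifted metric. We use the following standard facts [B1, B2, Sh], together with their versions for $F^{-1}$.

**(H1)** Every fixed point of $F^n$, $n\ge1$, has index $(-1)^u$.

**(H2)** If $A$ is a union of unstable leaves, $A'$ is a union of stable leaves, and their closures in $X$ meet, then $A\cap A'\neq\emptyset$. This is local product structure.

**(H3)** Suppose the set $K$ of points with bounded orbit is compact. Then the nonwandering set of $F|_K$ is a finite union of basic sets $\Lambda$, and the following hold.

- Every bounded forward orbit lies in some $W^s(\Lambda)$, which is a union of stable leaves.
- The entropy satisfies $h(K)=\max h(\Lambda)=\limsup\frac1n\log\#\mathrm{Fix}(F^n)$.
- If an unstable leaf $L$ meets $W^s(\Lambda)$, then the closure of $\bigcup_{n\ge0}F^nL$ contains $W^u(\Lambda)$.
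- Write $\Lambda\ge\Lambda'$ if $W^u(\Lambda)$ meets $W^s(\Lambda')$. This is a partial order, and $W^u(\Lambda)\cap W^s(\Lambda)=\Lambda$.

**(H4)** If $f$ is transitive, its periodic points are dense and $\#\mathrm{Fix}(f^n)\sim e^{nh(f)}$.

**Lemma 2.1.** *There is $\theta\in(0,1)$ with the following property. Let $Q\subset X$ be compact and let $Q_n=\bigcap_{j=0}^nF^{-j}Q$. Let $h\in\mathbb R$ bound the entropy of every invariant probability measure supported in $Q$. Then for each $\varepsilon>0$ and each compact disc $D$ in an unstable leaf there is $C$ with*
$$\int_{Q_n}\|{\wedge^k}DF^n\|\le C\theta^{n|k-u|}e^{n(h+\varepsilon)},\qquad \mathrm{vol}_u\,F^n(D\cap Q_n)\le Ce^{n(h+\varepsilon)}.$$

*Proof.* Fix a small $\delta>0$. The set $Q_n$ is covered by $O(e^{n(h+\varepsilon)})$ Bowen $(n,\delta)$-balls. Otherwise the usual proof of the variational principle, applied to maximal separated subsets of $Q_n$, would give an invariant measure on $Q$ of entropy greater than $h$.

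By the volume lemma [B2] and bounded distortion, the unstable Jacobian $J^uF^n$ has uniformly bounded integral over each Bowen ball. Hyperbolicity gives $\|\wedge^kDF^n\|\le C\theta^{n|k-u|}J^uF^n$. This proves the first estimate.

For the second, cover $D$ by finitely many small plaques. The part of a plaque inside one Bowen ball is mapped by $F^n$ into an unstable disc of bounded radius. ∎

The next consequence is essentially known; compare [RS, Ga].

**Lemma 2.2.** *The eigenvalues of largest modulus of $f^*$ on $H^*(M)$ occur only in degree $u$.*

*Proof.* Apply Lemma 2.1 with $Q=M$ to the integrals $\int\alpha\wedge f^{n*}\beta$ of closed forms. The spectral radius on $H^k(M)$ is then at most $\theta^{|k-u|}e^{h(f)}$. By (H1), (H3) and the Lefschetz formula, the spectral radius on $H^*(M)$ is at least $e^{h(f)}$. ∎

## 3. The base map and its pieces

In §§3–6, $p:M\to\Sigma$ is as in Theorem A and $f$ is an Anosov diffeomorphism of $M$. A finite cover of $M$ is again a bundle, with connected fibre, over a finite cover of $\Sigma$. So we may keep the conventions of §2 and assume that $\Sigma=\mathbb H^2/\Gamma$ is oriented.

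### 3.1. The base map

**Lemma 3.1.** *Some power of $f_*$ preserves $R=\ker(p_*:\pi_1M\to\Gamma)$.*

*Proof.* The group $R$ is a quotient of $\pi_1N$, so $H_1(R;\mathbb C)$ is a finite-dimensional $\Gamma$-module. It has finitely many irreducible quotients up to isomorphism. Choose a faithful Fuchsian representation $\rho:\Gamma\to SL_2(\mathbb C)$ such that the irreducible module $\mathrm{Ad}\,\rho$ is not one of them.

A cocycle in $Z^1(\pi_1M,\mathrm{Ad}\,\rho)$ restricts to an equivariant map $H_1(R;\mathbb C)\to\mathrm{Ad}\,\rho$, which must vanish. Hence $Z^1(\pi_1M,\mathrm{Ad}\,\rho)=Z^1(\Gamma,\mathrm{Ad}\,\rho)$.

The variety $\mathrm{Hom}(\Gamma,SL_2(\mathbb C))$ is smooth at $\rho$, with this tangent space [Go]. By dimension, its irreducible component $\mathcal C$ through $\rho$ is also an irreducible component of $\mathrm{Hom}(\pi_1M,SL_2(\mathbb C))$. There are finitely many components, so a power of $f_*$ preserves $\mathcal C$. The common kernel of the representations in $\mathcal C$ is $R$. ∎

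After passing to a power, there is therefore an orientation-preserving diffeomorphism $g$ of $\Sigma$ with $pf\simeq gp$. By homotopy lifting, $f$ is homotopic to a map $f_0$ with $pf_0=gp$.

### 3.2. Blocks

Let $\Delta<\Gamma$ be finitely generated and of infinite index, and put $Z=\mathbb H^2/\Delta$. Adding the ideal boundary circles gives a compact surface $\bar Z$.

Let $p:X\to Z$ be the pulled-back bundle. Compactify it as $\bar X=X\sqcup\partial\bar Z$, where $x_j\to\xi\in\partial\bar Z$ means $p(x_j)\to\xi$. For $A\subset X$, let $A_\infty$ be its set of limit points in $\partial\bar Z$. When $\Delta$ is trivial we write $X_0\cong\mathbb H^2\times N$ for $X$.

Suppose a diffeomorphism $\hat g$ of $Z$ lifts $g^r$, where $r\geq1$. Lifting the homotopy $f_0^r\simeq f^r$ gives a lift $F:X\to X$ of $f^r$ such that $pF$ is at bounded distance from $\hat gp$. Both $\hat g$ and $F$ extend to homeomorphisms of the compactifications, and they agree on $\partial\bar Z$.

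We call $(X,F)$ a **block** if the following hold.

- **(B1)** Each boundary circle contains finitely many fixed points, and at least four. They are alternately *sinks* and *sources*, meaning attracting and repelling fixed points both in $\bar Z$ and in $\bar X$.
- **(B2)** For each $n\ge1$, $d(z,\hat g^nz)\to\infty$ as $z\to\partial\bar Z$.
- **(B3)** All eigenvalues of $\hat g$ on $H_1(Z)$ have modulus one.

For a sink $a$, let $I_a$ be the open boundary arc containing $a$ and bounded by the two adjacent sources. Define $I_b$ for a source $b$ in the same way. Then $I_a\cap I_b\ne\emptyset$ exactly when $a$ and $b$ are adjacent.

A block is **regular** if $\Delta$ is trivial and there are exactly two sinks. It is **singular** if every boundary circle has at least three sinks. A cycle of length at least six contains no 4-cycle, so:

**(S)** *Given two sinks and two sources of a singular block, one of these sinks is not adjacent to one of these sources.*

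**Lemma 3.2.** *Suppose the Nielsen–Thurston decomposition of $g$ has a pseudo-Anosov piece. Then there is a singular block with the following property. For every lift $\tilde a\in\partial\mathbb H^2$ of one of its sinks, there are regular blocks whose two sources lie on opposite sides of $\tilde a$ and arbitrarily close to it. The same holds with sinks and sources exchanged.*

*If $g$ is pseudo-Anosov, the singular block can be taken on $X_0$, from the lift of a power that fixes a singularity and all its prongs.*

*Proof.* We use the description of surface automorphisms by geodesic laminations [Mi, HT, CB]. Pass to a power that preserves every piece and is isotopic to the identity on the periodic pieces. Let $\mathcal L^u$ and $\mathcal L^s$ be the unions of the unstable and stable laminations of the pseudo-Anosov pieces.

A component of $\Sigma\setminus\mathcal L^u$ is of one of two kinds. It may be an ideal polygon with at least three vertices. Otherwise it consists of a core with a crown attached along each boundary curve. The core is a closed geodesic or a subsurface on which $g$ acts as a multitwist.

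Take any component, and let $\Delta$ be its fundamental group. Its spikes end at finitely many points on each circle of $\partial\bar Z$. These alternate with the ends of the spikes of the corresponding component of $\Sigma\setminus\mathcal L^s$. A power of $g$ has a lift $\hat g$ fixing all these points. It moves every other boundary point away from a stable spike and towards an unstable one.

In the crowned case, replace $\Delta$ by a characteristic subgroup of finite index so that each boundary circle is covered with degree at least three. This is possible because free groups are residually finite. Then take a further power. A power of a multitwist lifts to a multitwist, so (B3) holds.

We check attraction and (B2). Let $\ell\subset\mathbb H^2$ be a side of a spike ending at $\tilde a$, and let $\tilde g$ be the lift of $\hat g$ fixing the ends of $\ell$. Let $t(z)$ be the position of the nearest-point projection of $z$ to $\ell$, measured by the transverse measure of $\mathcal L^s$ and increasing towards $\tilde a$. Along $\ell$ this measure is coarsely comparable to length. Quasi-isometries coarsely commute with projections to geodesics. Hence
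$$t(\tilde gz)=\mu\,t(z)+O(1),$$
where $\mu>1$ is the stretch factor. The same estimate holds for $t\circ p$ and the corresponding lift of $F$.

For large $T$, the half-planes $\{t>T\}$ embed in $Z$ and give a neighbourhood basis of $a$. So $a$ is attracting, and the displacement of each $\hat g^n$ tends to infinity at $a$. Sources are treated using the inverse. At a boundary point that is not fixed, (B2) is automatic.

Finally, the stable leaves of nonsingular periodic points are dense in $\mathcal L^s$. Choose a lift of one that crosses $\ell$ far towards $\tilde a$. Take a lift of a power of $g$ fixing the corresponding periodic point and its four separatrices. It has exactly four fixed points at infinity, and the estimate above shows that it defines a regular block. Its sources are the ends of the chosen leaf. ∎

### 3.3. Attractors in a block

In a block, the basins of the sinks under $F$ and of the sources under $F^{-1}$ are open and together cover $\partial\bar Z$. Their complement is the set $K$ of points with bounded orbit. So $K$ is compact and (H3) applies.

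A point of $X$ outside the basins of the sinks has bounded forward orbit. Such points exist, since $X$ is connected and there are at least two sinks. Thus $K\neq\emptyset$. We call a basic set **leading** if its entropy equals $h(K)$.

By (H3), the sinks, basic sets and sources form a Morse decomposition of $\bar X$. Let $\mathcal D$ be a *down-set*, that is, a family of basic sets closed under passing to smaller ones. Put
$$Y(\mathcal D)=\{\text{sinks}\}\cup\bigcup_{\Lambda\in\mathcal D}W^u(\Lambda),\qquad O(\mathcal D)=\{\text{basins of sinks}\}\cup\bigcup_{\Lambda\in\mathcal D}W^s(\Lambda).$$
Then $Y(\mathcal D)$ is a compact attractor with open basin $O(\mathcal D)\subset\bar X$. It attracts compact subsets of the basin uniformly [Co, Sh]. Writing $O^-$ for the same construction applied to $F^{-1}$, we have $\bar X\setminus Y(\mathcal D)=O^-(\mathcal D^c)$. We write ${\downarrow}\Lambda=\{\Lambda':\Lambda'\le\Lambda\}$.

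We will use the following compactness property.

**(C)** *If $A\subset O(\mathcal D)$ and $Q\subset X$ are compact, then all orbit segments from $A$ to $Q$ lie in one compact subset of $O(\mathcal D)\cap X$.*

Indeed, the forward orbit of $A$ has compact closure in $O(\mathcal D)$. Moreover, each boundary point other than a source has a neighbourhood whose forward orbit misses $Q$.

## 4. Leaves that meet cannot be separated at infinity

**Proposition 4.1.** *Let $(X_0,G)$ and $(X_0,G')$ be blocks, with leading basic sets $\Lambda$ and $\Lambda'$ respectively. If $W^u(\Lambda)$ meets $W^s(\Lambda')$, then $W^u(\Lambda)_\infty$ and $W^s(\Lambda')_\infty$ do not lie in disjoint closed arcs of $\partial\mathbb H^2$.*

*Proof.* Suppose they do. By (H2) and (H3), there are periodic points $x\in\Lambda$ and $x'\in\Lambda'$ whose leaves $L=W^u(x)$ and $L'=W^s(x')$ meet. Passing to powers and mixing components, we may assume that $x,x'$ are fixed and $\Lambda,\Lambda'$ are mixing. They are still leading. Let $h,h'$ be their entropies.

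Choose compact discs $D\subset L$ about $x$ and $D'\subset L'$ about $x'$. We estimate
$$i_n=\#(G^nD\cap G'^{-n}D')$$
in two ways.

*Step 1: a lower bound.* Fix a small product box around a point of $L\cap L'$. By Markov coding, for large $n$ the disc $G^nD$ contains at least $ce^{nh}$ disjoint local unstable plaques centred in any prescribed neighbourhood of $x$, for some $c>0$. If that neighbourhood is small, a fixed iterate of each such plaque crosses the box. The same applies to $G'^{-n}D'$. Inside the box, every unstable plaque meets every stable plaque. So for large $n$,
$$i_n\ge c'e^{n(h+h')}.\tag{4.1}$$

*Step 2: displacing $L$ from $L'$.* Choose a closed arc $J$ that contains $L_\infty$ in its interior and misses $L'_\infty$. Let $S\subset\mathbb H^2$ be the closed sector over $J$ with a large open ball about its vertex removed, so that $d(S,pL')\ge2$.

The set $S$ is a retract of $\mathbb H^2$, and $pL\setminus S$ is bounded. Interpolate along geodesics between the identity and a retraction, using a compactly supported cutoff equal to one on $pL\setminus S$. Smooth the result and take its product with $\mathrm{id}_N$. This gives a homotopy $\Psi_t$ of $X_0$, stationary outside a compact set, with
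$$\Psi_0=\mathrm{id},\qquad d(p\Psi_1L,\,pL')\ge1.$$

Let $\tau$ be a Thom form of the diagonal in $X_0\times X_0$. It is a closed $d$-form, and we take it supported on pairs at distance at most $\delta$. For small $\delta$, the form $(\Psi_1\times\mathrm{id})^*\tau$ vanishes on $L\times L'$. The homotopy formula gives a smooth form $\sigma$ with **compact support** in $X_0\times X_0$ such that
$$\tau=d\sigma\quad\text{on }L\times L'.\tag{4.2}$$

For $z\in L\cap L'$, let $P_z\subset L\times L'$ be the product of the two leafwise discs of radius $\eta$ about $z$. Take $\eta$ small and then $\delta\ll\eta$. By local product structure, the $P_z$ are disjoint and their interiors contain the support of $\tau|_{L\times L'}$. Each meets the diagonal once, transversally. Since $E^u$ and $E^s$ are oriented, all these intersections have the same sign. So we may assume $\int_{P_z}\tau=1$ for every $z$.

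The set $L\cap L'$ is bounded, because $L_\infty\cap L'_\infty=\emptyset$. Choose a compact $Q\subset X_0$ such that $Q\times Q$ contains $\operatorname{supp}\sigma$ and all the $P_z$.

*Step 3: an upper bound.* Take a smooth function $\psi:L\times L'\to[0,1]$ equal to one on $D\times D'$ and supported in the interior of a product $D_+\times D'_+$ of larger discs. Put
$$\psi_n(y,y')=\psi(G^{-n}y,\,G'^ny').$$
Then $|d\psi_n|\le C\theta^n$ for some $\theta<1$.

Let $v_n=\mathrm{vol}(G^nD_+\cap Q)\cdot\mathrm{vol}(G'^{-n}D'_+\cap Q)$, using leafwise volumes. Because $\Lambda$ and $\Lambda'$ are leading, (C) and Lemma 2.1 give $v_n\le Ce^{n(h+h'+2\varepsilon)}$.

On each $P_z$, the function $\psi_n$ oscillates by at most $C\theta^n$. For large $n$, every $P_z$ meeting its support lies in $G^nD_+\times G'^{-n}D'_+$. Therefore
$$i_n\le\sum_z\psi_n(z,z)\le\Big|\int_{L\times L'}\psi_n\tau\Big|+C\theta^nv_n.$$
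By (4.2) and Stokes' theorem,
$$\Big|\int_{L\times L'}\psi_n\tau\Big|=\Big|\int_{L\times L'}d\psi_n\wedge\sigma\Big|\le C\theta^nv_n.$$
So $i_n\le C\theta^ne^{n(h+h'+2\varepsilon)}$. For small $\varepsilon$ this contradicts (4.1). ∎

## 5. Proof of Theorem A(1)

Assume that $f$ is transitive.

**Case 1: $g$ is not isotopic to a pseudo-Anosov map.** A power of $g$ preserves an essential simple closed curve up to isotopy. If the curve separates, pass to a double cover of $\Sigma$ that is nontrivial on both sides of it; its lifts do not separate. So we may assume that $g$ is the identity on an annulus $A$ around a nonseparating curve.

The map $f_0$ preserves $M_1=p^{-1}(A)$ and $M_2=p^{-1}(\overline{\Sigma\setminus A})$. Let $M'\to M$ be the connected double cover dual to the curve. The preimage of each of $M_1$, $M_2$ and $M_1\cap M_2$ consists of two copies, and $f_0$ has a lift preserving every copy. Let $f'$ be the corresponding lift of $f$. By Mayer–Vietoris, the Lefschetz numbers satisfy
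$$\mathrm{Lef}(f'^n)=2\,\mathrm{Lef}(f^n).$$
By (H1), $\#\mathrm{Fix}(f'^n)=2\,\#\mathrm{Fix}(f^n)$. But $f$ and $f'$ are both transitive and have the same entropy. This contradicts (H4).

**Case 2: $g$ is isotopic to a pseudo-Anosov homeomorphism $g_0$.** Let $(X_0,F)$ be the singular block of Lemma 3.2. After taking powers, $F$ lifts $f$, and the corresponding lift $\hat g_0$ fixes a singularity and its prongs.

Let $\Lambda$ be a leading basic set. The set $W^u(\Lambda)_\infty$ consists of sinks, and $W^s(\Lambda)_\infty$ consists of sources. By Proposition 4.1 with $G=G'=F$, each has at least two points. By (S), there are a sink $a\in W^u(\Lambda)_\infty$ and a source $b\in W^s(\Lambda)_\infty$ that are not adjacent.

The basin of $a$ in $X_0$ is an invariant union of stable leaves that meets $W^u(\Lambda)$. So its closure contains $\Lambda$. The same is true of the basin of $b$, which is a union of unstable leaves. By (H2), these two open sets meet.

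By (H4), their intersection contains a lift $x$ of a periodic point. Say $\gamma F^nx=x$ with $\gamma\in\Gamma$. By (H1), the Nielsen class of this periodic point has nonzero index. It therefore persists under the homotopy from $f^n$ to a fibre-preserving map covering $g_0^n$ [Ji]. Hence $\gamma\hat g_0^n$ fixes some $q\in\mathbb H^2$.

The maps $F$ and $\hat g_0$ induce the same automorphism of $\Gamma$. So $d(pF^jx,\hat g_0^jq)$ is $n$-periodic in $j\in\mathbb Z$, and in particular bounded. It follows that $\hat g_0^jq\to a$ and $\hat g_0^{-j}q\to b$ as $j\to\infty$.

But $q$ lies in a closed $\hat g_0$-invariant quadrant bounded by two adjacent separatrices of the singularity. The ideal boundary of this quadrant is the arc between one sink and one adjacent source. So $a$ and $b$ are adjacent, a contradiction. ∎

## 6. Proof of Theorem A(2)

### 6.1. Reductions

The hypothesis on the monodromy passes to finite covers of $M$. Indeed, if a diffeomorphism of $N$ is homotopic to the identity, then any lift to a finite cover of $N$ is homotopic to a deck transformation.

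So, after making the reductions of §§2–3, we may assume that $\Gamma$ acts trivially on $H^*(X_0)=H^*(N)$. All lifts of $f$ to $X_0$ then induce the same ring automorphism $\varphi$ of $H^*(N)$.

Let $\lambda$ be the spectral radius of $\varphi$. By Poincaré duality it is also the spectral radius of $\varphi^{-1}$. Let $V^\pm\subset H^*(N)$ be the sum of the generalized eigenspaces for eigenvalues of modulus $\lambda^{\pm1}$. The cup product pairs $V^+$ and $V^-$ nondegenerately.

First suppose that $g$ has no pseudo-Anosov piece. After taking a power, $g$ is a multitwist, so $g^*$ is unipotent. The map $f_0$ acts as $g^*\otimes\varphi$ on the $E_2$ page $H^*(\Sigma)\otimes H^*(N)$ of the Serre spectral sequence. The only possible differential is $d_2:E_2^{0,j}\to E_2^{2,j-1}$.

The column $H^1(\Sigma)\otimes H^*(N)$ survives. So $f^*$ has spectral radius $\lambda$, and Lemma 2.2 forces $V^+\subset H^{u-1}(N)$. By equivariance, $d_2$ then vanishes on $H^0(\Sigma)\otimes V^+$. Thus an eigenvalue of modulus $\lambda$ occurs on $H^{u-1}(M)$, contradicting Lemma 2.2.

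We may therefore assume that Lemma 3.2 applies. In what follows, $(X,F)$ is a block and $F$ lifts $f^r$.

**Lemma 6.1.** $h(K)\le r\log\lambda$.

*Proof.* The map $F^n$ is boundedly homotopic to a fibre-preserving map covering $\hat g^n$. By (B2), fixed points stay in a compact set throughout the homotopy. Perturb $\hat g^n$ on a compact set so that it has finitely many fixed points, and lift the perturbation. The product formula for the index of a fibre map [Ji], together with (H1), gives
$$\#\mathrm{Fix}(F^n)=|\mathrm{ind}(\hat g^n,Z)|\cdot|\mathrm{Lef}(\varphi^{rn})|.$$
On $\bar Z$, each sink has index $1$ and each source has index $0$. So
$$\mathrm{ind}(\hat g^n,Z)=\mathrm{Lef}(\hat g^n|_{\bar Z})-\#\{\text{sinks}\},$$
which is bounded by (B3). Hence $\#\mathrm{Fix}(F^n)\le C\lambda^{rn}$, and (H3) finishes the proof. ∎

### 6.2. Cycles

For an open set $O\subset\bar X$, let $\Omega(O)$ be the complex of smooth forms on $X$ whose support has closure in $\bar X$ contained in $O$. Put
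$$\mathcal H_k(O)=H^{d-k}(\Omega(O)).$$
Partitions of unity give a Mayer–Vietoris sequence
$$\mathcal H_k(O_1)\oplus\mathcal H_k(O_2)\to\mathcal H_k(O_1\cup O_2)\to\mathcal H_{k-1}(O_1\cap O_2).$$
We call a closed form in $\Omega(O(\mathcal D))$ a **cycle in $O(\mathcal D)$**. Let $h(\mathcal D)$ be the largest entropy of a member of $\mathcal D$, with $h(\emptyset)=-\infty$.

**Lemma 6.2.** *Let $O=O(\mathcal D)$.*

1. *The space $\mathcal H_k(O)$ is finite-dimensional. Integration pairs it perfectly with the $k$-th cohomology of the forms on $O\cap X$ that vanish near $O\cap\partial\bar Z$.*
2. *The spectral radius of $F_*=(F^{-1})^*$ on $\mathcal H_k(O)$ is at most $\theta^{|k-u|}e^{h(\mathcal D)}$.*

*Proof.* (1) Extend the bundle over $\bar Z$. Its total space is a compact oriented manifold with boundary, which maps onto $\bar X$ by collapsing the boundary fibres. Let $O'$ be the preimage of $O$. By the Poincaré lemma and partitions of unity, the two complexes in the statement compute $H_c^*(O')$ and $H^*(O',\partial O')$. The pairing is Poincaré–Lefschetz duality.

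For finiteness, choose an open neighbourhood $O_1$ of $Y(\mathcal D)$ with compact closure in $O$. The image of $\mathcal H_k(O_1)$ in $\mathcal H_k(O)$ is finite-dimensional. A high power of the automorphism $F_*$ carries any given finite set of classes into this image. So $\mathcal H_k(O)$ is finite-dimensional.

(2) Let $\alpha$ be a cycle in $O$, and let $\beta$ be a closed $k$-form on $O\cap X$ vanishing near the boundary. The closure of the forward orbit of $\operatorname{supp}\alpha$ meets $\operatorname{supp}\beta$ in a compact subset of $X$. By (C), there is a compact $Q\subset O\cap X$ such that $\alpha\wedge F^{n*}\beta$ is supported in $Q_n$ for every $n$.

Every invariant measure on $Q$ is carried by members of $\mathcal D$. Lemma 2.1 therefore bounds the exponential growth rate of $\int F^n_*\alpha\wedge\beta$ as claimed, and part (1) turns this into a bound on the spectral radius. ∎

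### 6.3. Flux

The surface $Z$ is homotopy equivalent to a graph, and the monodromy is trivial on cohomology. So every $w\in H^*(N)$ is the fibre restriction of a closed form $\tilde w$ on $X$.

Let $\alpha$ be a cycle. The set $(\operatorname{supp}\alpha)_\infty$ is a compact subset of the union of the arcs $I_a$ over the sinks $a$. Given a sink $a$, choose a smooth function $\chi$ on $X$ that equals one near the part of this set in $I_a$, and zero near the rest of it. Define the **flux of $\alpha$ at $a$** by
$$\Phi_a(\alpha,w)=\int_X\alpha\wedge d\chi\wedge\tilde w.$$
The integrand has compact support, and only its top-degree part contributes.

By Stokes' theorem, the flux does not depend on $\chi$, and it depends only on the class of $\alpha$. It does not depend on $\tilde w$ either: we may take $\chi$ supported over a contractible part of $Z$, where two choices of $\tilde w$ differ by an exact form.

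The functions $\chi$ for the different sinks sum to one near $(\operatorname{supp}\alpha)_\infty$. So Stokes' theorem gives the conservation law
$$\sum_a\Phi_a(\alpha,w)=0.\tag{6.1}$$
A change of variables gives
$$\Phi_a(F_*\alpha,w)=\Phi_a(\alpha,\varphi^rw).\tag{6.2}$$

Let $\mathcal H^{\rm top}\subset\mathcal H_*$ be the sum of the generalized eigenspaces of $F_*$ for eigenvalues of modulus $\lambda^r$. By (6.2), if $w\in V^+$ then $\Phi_a(\cdot,w)$ vanishes on all the other generalized eigenspaces.

Call a basic set $\Lambda$ **outgoing** if some cycle $\alpha$ in $O({\downarrow}\Lambda)$ has $\Phi_a(\alpha,w)\ne0$ for some sink $a$ and some $w\in V^+$. Define **incoming** in the same way, using $F^{-1}$, the space $V^-$, and the fluxes $\Phi_b^-$ at the sources.

**Lemma 6.3.** *If a down-set $\mathcal D$ has no outgoing member, then $\Phi_a(\alpha,w)=0$ for every cycle $\alpha$ in $O(\mathcal D)$, every sink $a$ and every $w\in V^+$.*

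*Proof.* By Lemmas 6.1 and 6.2, $\mathcal H_k^{\rm top}(O(\mathcal D'))=0$ for every down-set $\mathcal D'$ and every $k\neq u$. It vanishes for all $k$ when $\mathcal D'=\emptyset$.

The assignment $\mathcal D'\mapsto O(\mathcal D')$ preserves unions and intersections. The Mayer–Vietoris sequence is $F_*$-equivariant, so it remains exact on the top parts. Hence
$$\mathcal H_u^{\rm top}(O(\mathcal D_1))\oplus\mathcal H_u^{\rm top}(O(\mathcal D_2))\to\mathcal H_u^{\rm top}(O(\mathcal D_1\cup\mathcal D_2))$$
is onto. By induction, $\mathcal H^{\rm top}(O(\mathcal D))$ is spanned by cycles in the sets $O({\downarrow}\Lambda)$ with $\Lambda\in\mathcal D$. These cycles have zero flux on $V^+$. ∎

**Lemma 6.4.** *Some basic set is both incoming and outgoing.*

*Proof.* Let $\mathcal D$ be the family of basic sets that are not outgoing. It is a down-set.

Fix a sink $a$ and an adjacent source $b$. Choose a smooth function $\chi_a$ on $Z$ equal to one near $I_a$, and to zero near $I_{a'}$ for every other sink $a'$. Choose $\chi_b$ in the same way, using the sources. Pulled back to $X$, these functions compute $\Phi_a$ and $\Phi_b^-$ for all cycles.

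Near the boundary, $\chi_b$ varies only at the two sinks adjacent to $b$. The function $\chi_a$ equals one at one of them and zero at the other. So Stokes' theorem gives $\int_Zd\chi_a\wedge d\chi_b=\pm1$.

Choose homogeneous classes $w\in V^+$ and $w'\in V^-$ with $\int_Nw\wedge w'\ne0$, and put $\beta=d\chi_a\wedge\tilde w$. This closed form vanishes near every boundary point other than the sources, so it is a cycle for $F^{-1}$. Integration along the fibre gives
$$\Phi_b^-(\beta,w')=\pm\int_Nw\wedge w'\ne0.$$

By Lemma 6.3, $\int\alpha\wedge\beta=0$ for every cycle $\alpha$ in $O(\mathcal D)$. By Lemma 6.2(1), we can write $\beta=d\sigma$ on $O(\mathcal D)\cap X$, with $\sigma$ vanishing near $O(\mathcal D)\cap\partial\bar Z$.

Choose a function $\rho\in\Omega(O(\mathcal D))$ equal to one near $Y(\mathcal D)$. Then $\rho\sigma$ has compact support in $X$. The form
$$\beta'=\beta-d(\rho\sigma)$$
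has the same fluxes as $\beta$ and vanishes near $Y(\mathcal D)$. So it is a cycle for $F^{-1}$ in $O^-(\mathcal D^c)$ with nonzero flux on $V^-$.

By Lemma 6.3 applied to $F^{-1}$, some member of $\mathcal D^c$ is incoming. It is outgoing by the definition of $\mathcal D$. ∎

### 6.4. Flux produces heteroclinic intersections

From now on, $(X,F)$ is the singular block of Lemma 3.2. Let $\pi:X_0\to X$ be the covering. It extends continuously to the part of $\partial\mathbb H^2$ lying over $\partial\bar Z$.

For each sink $a$, choose a lift $\tilde a$ and a regular block $(X_0,G_a)$ whose sources bound a short open arc $J$ containing $\tilde a$. Take $J$ so short that the closed half-plane over a slightly larger arc embeds in $\bar Z$, with its ideal arc inside $I_a$. For each source $b$, choose $G_b$ in the same way, with its two sinks on either side of a lift of $b$.

**Lemma 6.5.** *Suppose a cycle $\alpha$ in $O({\downarrow}\Lambda)$ has $\Phi_a(\alpha,\cdot)\ne0$ on $V^+$. Then $W^u(\Lambda)$ meets $\pi W^s(\Lambda_a)$ for some leading basic set $\Lambda_a$ of $G_a$.*

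*Proof.* Let $G_a$ lift $f^m$. Let $\mathcal E$ be the down-set of basic sets of $G_a$ that are not greater than or equal to any leading one. By Lemma 6.1,
$$h(\mathcal E)<m\log\lambda.\tag{6.3}$$

Consider the compact set $A=\bar X_0\setminus O(\mathcal E)$. Its only ideal points are the two ends of $J$. By (H3), $A\cap X_0$ lies in the closure of the union of the stable sets of the leading basic sets. Similarly, $Y({\downarrow}\Lambda)\cap X$ lies in the closure of $W^u(\Lambda)$. The ends of $J$ do not project to sinks of $F$. So if $\pi(A)$ meets $Y({\downarrow}\Lambda)$, the lemma follows from (H2).

Suppose instead that these two compact sets are disjoint. For large $n$, the cycle $\alpha_n=F_*^n\alpha$ is supported in an arbitrarily small neighbourhood of $Y({\downarrow}\Lambda)$. We may thus assume that the closure of its support misses $\pi(A)$ and meets $I_a$ only inside $\pi(J)$.

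Then $\pi^*\alpha_n$ is a cycle for $G_a$ in $O(\mathcal E)$. Compute its flux at the sink of $G_a$ in $J$, using a cutoff supported over the embedded half-plane. The result is $\Phi_a(\alpha_n,\cdot)$, which is nonzero on $V^+$ by (6.2).

Now (6.2), applied to $G_a$, shows that $(G_a)_*$ has an eigenvalue of modulus $\lambda^m$ on $\mathcal H_*(O(\mathcal E))$. This contradicts (6.3) and Lemma 6.2(2). ∎

### 6.5. End of the proof

Take $\Lambda$ both incoming and outgoing. By (6.1), a cycle witnessing that $\Lambda$ is outgoing has nonzero flux on $V^+$ at two different sinks. In the same way we obtain two different sources. By (S), among these there are a sink $a$ and a source $b$ with $I_a\cap I_b=\emptyset$.

Lemma 6.5 and its version for $F^{-1}$ give leading basic sets $\Lambda_a$ of $G_a$ and $\Lambda_b$ of $G_b$ such that
$$\pi W^u(\Lambda_b)\cap W^s(\Lambda)\ne\emptyset,\qquad W^u(\Lambda)\cap\pi W^s(\Lambda_a)\neq\emptyset.$$
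By (H3) and (H2), $F^n\pi W^u(\Lambda_b)$ meets $\pi W^s(\Lambda_a)$ for some $n\ge0$. So some lift $T:X_0\to X_0$ of $F^n$ satisfies
$$T\,W^u(\Lambda_b)\cap W^s(\Lambda_a)\ne\emptyset.$$

The set $T\Lambda_b$ is a leading basic set of the regular block $TG_bT^{-1}$. Since $F$ preserves $I_b$, the two sinks of this block lie in one component of the preimage of $I_b$ in $\partial\mathbb H^2$. The two sources of $G_a$ lie in one component of the preimage of $I_a$. These components are disjoint arcs, which contradicts Proposition 4.1. ∎

## 7. Products and geometric manifolds

**Lemma 7.1.** *Let $B$ be a closed oriented aspherical manifold of positive dimension. Suppose $\pi_1B$ is Hopfian and every nontrivial normal subgroup has trivial centralizer. Let $N$ be closed and let $q:B\times N\to B$ be the projection. Then every diffeomorphism $f$ of $B\times N$ has a power with $qf^j\simeq gq$ for some homotopy equivalence $g$ of $B$.*

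*Proof.* The map $q_j=qf^j$ is onto on fundamental groups. The images of $\pi_1B$ and $\pi_1N$ are commuting normal subgroups, so one of them is trivial.

Suppose the image of $\pi_1B$ is trivial for every $j\ge1$. Then each restriction $q_j|_{B\times\mathrm{pt}}$ is null-homotopic. If $\omega$ is the orientation class of $B$, then
$$\langle q_i^*\omega,\ f_*^{-j}[B\times\mathrm{pt}]\rangle$$
equals $1$ for $i=j$ and $0$ for $i>j$. So the classes $q_i^*\omega$ are linearly independent, which is impossible.

Hence some $q_j$ with $j\ge1$ kills $\pi_1N$. It induces an epimorphism of $\pi_1B$, which is an automorphism because the group is Hopfian. ∎

**Proof of Theorem B.** Every finite cover of a product is covered by a product of finite covers. So we may assume the conventions of §2.

When Lemma 7.1 applies, a power of $f$ acts as $g^*\otimes\varphi$ on the graded space associated with the Serre filtration of $H^*(B)\otimes H^*(N)$. Here $\varphi$ is an automorphism of $H^*(N)$.

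*Negatively curved and locally symmetric $B$.* A locally symmetric space of noncompact type is finitely covered by a product of irreducible ones. We absorb all but one factor into $N$. If $B$ is now a surface, Theorem A(2) applies.

Otherwise $\mathrm{Out}(\pi_1B)$ is finite [GL, §4]. The hypotheses of Lemma 7.1 hold: for torsion-free nonelementary hyperbolic groups, the Hopf property is due to Sela [Se] and the centralizer condition is standard. For irreducible lattices, they follow from residual finiteness and Borel density.

After taking a power, $g\simeq\mathrm{id}$. An eigenvalue of $\varphi$ of largest modulus, occurring in degree $k$, then occurs for $f^*$ in both degrees $k$ and $k+\dim B$. This contradicts Lemma 2.2.

*Three-dimensional $B$.* We use geometrization and the standard consequences collected in [AFW]. The hyperbolic case is done.

If $B$ is Seifert fibred, then its base orbifold is hyperbolic, and $B$ is finitely covered by a principal circle bundle over a hyperbolic surface. The corresponding cover of $B\times N$ fibres over that surface with homotopically trivial monodromy. So Theorem A(2) applies.

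In the remaining case, $B$ has a nontrivial JSJ decomposition and is not a Sol manifold. Pass to an orientable finite cover in which every Seifert piece is a product $S\times S^1$ with $\chi(S)<0$. The group $\pi_1B$ is torsion-free and residually finite, and it acts acylindrically and nonelementarily on the JSJ tree. So Lemma 7.1 applies.

By Waldhausen's theorem and uniqueness of the JSJ decomposition, we may take a power of $g$ to be a homeomorphism preserving every piece and every torus. After a further power, all the Lefschetz numbers of $g^n$ on these vanish:

- On a hyperbolic piece, $g$ is homotopic to the identity, and the Euler characteristic is zero.
- On a piece $S\times S^1$, $g$ fixes the central fibre class, so the traces cancel in pairs.
- On a JSJ torus, $g$ therefore fixes a nonzero class in $H_1$, so $\det(I-g_*^n)=0$. This reflects the absence of Anosov tori proved in [RRU].

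By Mayer–Vietoris, $\mathrm{Lef}(g^n)=0$. Hence $\mathrm{Lef}(f^n)=\mathrm{Lef}(g^n)\,\mathrm{Lef}(\varphi^n)=0$ for all $n\ge1$. Since $f$ has periodic points, this contradicts (H1). ∎

**Proof of Corollary C.** A nonflat closed nonpositively curved locally symmetric space has a finite cover diffeomorphic to $B\times T^k$, with $B$ of noncompact type [Eb]. Theorem B excludes it.

In dimension four, [N3] excludes all Anosov diffeomorphisms for every nonflat geometry except four.

For $\mathbb H^2\times\mathbb R^2$ and reducible $\mathbb H^2\times\mathbb H^2$, the manifold is finitely covered by a product with a hyperbolic surface. Theorem A(2) applies.

For $S^2\times\mathbb R^2$ and $S^2\times\mathbb H^2$, pass to a finite cover that satisfies the conventions of §2 and is an oriented $S^2$-bundle over an oriented surface. This is not a torus, so $u=2$ by [Fr, Ne]. Its intersection form is unimodular, indefinite and of rank two, so it has finitely many integral isometries. Thus $f^*$ has spectral radius one on $H^2$, as it does on $H^0$. This contradicts Lemma 2.2.

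So $M$ is flat, and the conjugacy follows from [Fr, Ma]. ∎
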